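\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

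\title[Elliptic Dedekind sums and congruence fibering]{Elliptic Dedekind sums, the Kubota symbol and congruence fibering of Bianchi orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\q$ be an ideal of norm at least $5$ in an imaginary quadratic field. Using congruences for elliptic Dedekind sums, we show that every character of the principal congruence subgroup $\Gamma(\q)$ which extends to the subgroup of level $\q$ in $SL_3$, in particular the Kubota symbol, is the reduction of an integer-valued homomorphism. It follows that the groups $\Gamma(\q^k)$ form a RFRS tower. Hence every Bianchi orbifold has a congruence cover that fibers over the circle, with level a power of any prescribed prime. This answers a question of Baker and Reid.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Congruence covers of Bianchi orbifolds}

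Let $K=\Q(\sqrt{-D})$, with $D>0$ squarefree, and let $\OO$ be its ring of integers. For a nonzero ideal $\q$ of $\OO$, consider the principal congruence subgroup and its quotient of hyperbolic space,
\begin{equation}
\Gamma(\q)=\ker\big(SL_2(\OO)\to SL_2(\OO/\q)\big),\qquad Y(\q)=\Gamma(\q)\backslash\mathbb{H}^3 .
\end{equation}
In \cite{Ag}, Agol proves that the Bianchi orbifold $Y(\OO)$ has a finite cover which fibers over the circle. His criterion is the existence of a \emph{RFRS tower}, that is, a cofinal chain of normal subgroups of finite index in which each successive quotient factors through a free abelian group. The covers obtained in this way need not be congruence covers.

A question of Baker and Reid, recorded in \cite{AS}, asks whether a congruence cover can be found. The closest result we know is due to Agol and Stover \cite{AS}. They construct a RFRS tower of congruence subgroups when $D\not\equiv 7\pmod 8$, by embedding a subgroup of finite index in $SO(4,1;\Z)$ and working at the prime $2$. Their general criterion at a prime above $p$ requires the abelianization of a congruence subgroup to have no $p$-torsion, and this is hard to control as $K$ and $p$ vary.

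The underlying problem is to lift finite characters of $\Gamma(\q)$ to $\Z$. The characters which are known explicitly are of two kinds. The first kind factor through $\Gamma(\q)/\Gamma(\q^2)$. The second is Kubota's residue symbol $\smat abcd\mapsto\leg bd$ \cite{Ku}, which accounts for the congruence kernel of $SL_n(\OO)$ when $n\geq3$ \cite{BMS}.

For the residue symbol, the lifting problem is older than the question above. Over $\Q$, Dedekind's congruence
\begin{equation}\label{dedekind}
12\,d\,s(b,d)\equiv d+1-2\leg bd \pmod 8\qquad(d>0\text{ odd})
\end{equation}
expresses the Jacobi symbol through a Dedekind sum, see \cite{RG}. Sczech \cite{Sc1} introduced elliptic Dedekind sums and showed that they give homomorphisms from congruence subgroups of $SL_2(\OO)$ to $\CC$. In \cite{Sc2} he studied their relation to power residue symbols and conjectured analogues of \eqref{dedekind}. Congruences of this type for the quadratic symbol were proved by Ito \cite{It1,It2}.

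In this paper we show that elliptic Dedekind sums lift both kinds of characters, for every $K$ and without raising the level.

\subsection{Main result}
For $n\geq 3$ let $\Gamma_n(\q)$ be the principal congruence subgroup of level $\q$ in $SL_n(\OO)$. We embed $\Gamma(\q)$ in its upper left corner. We write $\Nm$ for the absolute norm. The following statement collects Theorem \ref{thm-cong}, Corollary \ref{cor-fiber} and Theorem \ref{thm-stable}.

\begin{theorem}\label{main}
Let $K$ be any imaginary quadratic field.
\begin{enumerate}
\item If $\Nm\q\geq5$, then $\Gamma(\q)$ has a free abelian quotient $\Gamma(\q)/\NN(\q)$, defined by elliptic Dedekind sums, through which the natural maps
\[
\Gamma(\q)\to\Gamma(\q)/\Gamma(\q^2)\qquad\text{and}\qquad\Gamma(\q)\to\Gamma_n(\q)^{\mathrm{ab}}\quad(n\geq3)
\]
both factor.
\item If $\Nm\q\geq5$, then $\Gamma(\q)\supset\Gamma(\q^2)\supset\Gamma(\q^3)\supset\cdots$ is a RFRS tower.
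\item For every nonzero ideal $\fn$ and every nonzero prime ideal $\p$, the manifold $Y(\fn\p^k)$ fibers over the circle for all sufficiently large $k$.
\end{enumerate}
\end{theorem}

\begin{remark}
The bound $5$ cannot be lowered, since $-1$ is an element of finite order of $\Gamma(2)$ which does not lie in $\Gamma(4)$. Part (3) implies that every noncompact congruence arithmetic hyperbolic $3$-orbifold has a fibered congruence cover. We obtain no bound for $k$, and we prove nothing about compact orbifolds. For these the analogue of (3) fails at some primes, because there are congruence towers of rational homology spheres \cite{CD,BE}.
\end{remark}

Our argument makes no attempt to bound the torsion in $H_1(\Gamma(\q),\Z)$. We use homomorphisms of the form
\[
\smat abcd\longmapsto\frac1d\sum_{dz=0}f(z)g(bz)-f(0)g(0),
\]
where $f$ and $g$ are functions on an elliptic curve with complex multiplication by $\OO$, with poles at the nonzero $\q$-torsion points. The work lies in choosing $f$ and $g$. Firstly, we choose them so that every term with $z\neq0$ is $\p$-integral, while $f(0)g(0)$ has a denominator almost as large as the $\p$-part of $\q^2$. The homomorphism then detects $d$ modulo that part of $\q^2$. Secondly, we build them from a function whose rotations by roots of unity add up to $1$. Such a function replaces the half-system in Gauss's lemma, and the homomorphism then detects the residue symbol.

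In Section \ref{sec-hom} we construct the homomorphisms. In Section \ref{sec-app} we state Lemma \ref{key}, which provides the two choices of functions, and deduce Theorem \ref{main} from it. The lemma is proved in Section \ref{sec-proof}.

\section{The Dedekind homomorphisms \texorpdfstring{$\Psi_{f,g}$}{Psi}}\label{sec-hom}

The homomorphisms of this section are smoothed forms of those of Sczech \cite{Sc1}. We give a direct proof of the property we need, by an elliptic version of the classical residue proof of the reciprocity law for Dedekind sums.

\subsection{The Eisenstein--Kronecker function}
We regard $K$ and $\overline\Q$ as subfields of $\CC$. Let $L\subset\CC$ be a lattice with $\OO L=L$, and put $E=\CC/L$. For a nonzero ideal $\fa$, the group $E[\fa]$ of points killed by $\fa$ is isomorphic to $\OO/\fa$.

Let $\zeta_L$ be the Weierstrass zeta function and let $\pi A$ be the area of $E$. There is a unique constant $s_2$ for which
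\begin{equation}
E_1(z)=\zeta_L(z)-s_2z-\bar z/A
\end{equation}
is $L$-periodic \cite{We}. The function $E_1$ is odd and smooth on $E\setminus\{0\}$, the difference $E_1(z)-1/z$ is smooth near $0$, and $\partial E_1/\partial\bar z=-1/A$. For nonzero $d\in\OO$ we have
\begin{equation}\label{dist}
\sum_{t\in E[d]}E_1(z+t)=d\,E_1(dz),
\end{equation}
since the difference of the two sides is entire, periodic and odd.

\begin{definition}(The space of test functions.)
Let $\q\neq\OO$ be a nonzero ideal. We denote by $\FF(L,\q)$ the space of meromorphic functions on $E$ whose poles are simple and lie in $E[\q]\setminus\{0\}$. Such a function $f$ is integrable, and we write $\langle f\rangle$ for its mean value on $E$.
\end{definition}

Let $\rho_f(s)$ be the residue of $f\,dz$ at $s$. Then
\begin{equation}\label{partial}
\sum_s\rho_f(s)=0\qquad\text{and}\qquad f(z)=\langle f\rangle+\sum_s\rho_f(s)E_1(z-s).
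\end{equation}
Indeed, the first identity shows that the sum in the second is meromorphic. It therefore differs from $f$ by a constant, and $E_1$ has mean value zero.

\subsection{The three-term relation}
We call a column vector $u\in\OO^2$ \emph{unimodular} if its entries generate $\OO$. For $z\in E$ we have a point $zu\in E^2$, and for $P\in E^2$ we have a point $\det(u,P)\in E$. A unimodular vector is the first column of a matrix in $SL_2(\OO)$, so the subgroup $Eu$ is exactly the kernel of $P\mapsto\det(u,P)$.

\begin{definition}(The elliptic Dedekind sum.)
Let $u_1,u_2$ be unimodular, and let $P\in E^2$ lie outside $Eu_1\cup Eu_2$. If $\det(u_1,u_2)\neq0$, we put
\begin{equation}
S(u_1,u_2;P)=\frac1{\det(u_1,u_2)}\sum_{z_1u_1+z_2u_2=P}E_1(z_1)E_1(z_2).
\end{equation}
The sum is finite, and $z_1,z_2\neq0$ in each term. If $\det(u_1,u_2)=0$, we put $S(u_1,u_2;P)=0$.
\end{definition}

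The sum $S$ is antisymmetric in $u_1$ and $u_2$, and
\begin{equation}\label{equiv}
S(\gamma u_1,\gamma u_2;\gamma P)=S(u_1,u_2;P),\qquad\gamma\in SL_2(\OO).
\end{equation}
It does not change when $u_1$ is multiplied by a unit $\epsilon$, because $E_1(z)=\epsilon E_1(\epsilon z)$ by \eqref{dist}.

\begin{lemma}\label{three}
Let $u_1,u_2,u_3$ be unimodular. There are functions $R_1,R_2,R_3$ on $E\setminus\{0\}$ such that
\begin{equation}\label{three-eq}
S(u_2,u_3;P)+S(u_3,u_1;P)+S(u_1,u_2;P)=\sum_{i=1}^3R_i\big(\det(u_i,P)\big)
\end{equation}
for all $P$ outside $Eu_1\cup Eu_2\cup Eu_3$.
\end{lemma}

\begin{proof}
If two of the vectors are proportional, they differ by a unit and the left-hand side is zero. So assume that
\[
\delta_1=\det(u_2,u_3),\qquad\delta_2=\det(u_3,u_1),\qquad\delta_3=\det(u_1,u_2)
\]
are all nonzero. Since $\sum\delta_iu_i=0$, the set
\[
C_P=\{(z_1,z_2,z_3)\in E^3: z_1u_1+z_2u_2+z_3u_3=P\}
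\]
is a finite disjoint union of curves of genus one, on which $\omega=dz_i/\delta_i$ is a nowhere vanishing differential independent of $i$. No two coordinates vanish at the same point of $C_P$, by the hypothesis on $P$.

Consider the form $\eta=E_1(z_1)E_1(z_2)E_1(z_3)\,\omega$ on $C_P$. Its integral over a small circle around a point with $z_3=0$ tends to $2\pi i\,E_1(z_1)E_1(z_2)/\delta_3$, and similarly for the other coordinates. By Stokes' theorem, the left-hand side of \eqref{three-eq} equals
\[
-\frac1{2\pi i}\int_{C_P}d\eta=\frac1{2\pi iA}\sum_{j=1}^3\overline{\delta_j}\int_{C_P}\prod_{k\neq j}E_1(z_k)\ \overline\omega\wedge\omega .
\]
The $j$-th integral converges absolutely whenever $P\notin Eu_j$. Translating $z_j$ by $s$ carries $C_P$ to $C_{P+su_j}$ and preserves its integrand. Hence this integral depends only on $P$ modulo $Eu_j$, that is, only on $\det(u_j,P)$.
\end{proof}

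\subsection{The homomorphism}
From now on $a,b,c,d$ denote the entries of $\gamma=\smat abcd$.

\begin{definition}(The Dedekind homomorphism.)
Let $f,g\in\FF(L,\q)$ with $\langle f\rangle=0$. For $\gamma\in\Gamma(\q)$ we put
\begin{equation}\label{psi}
\Psi_{f,g}(\gamma)=\frac1d\sum_{z\in E[d]}f(z)g(bz)-f(0)g(0).
\end{equation}
This makes sense because $d\equiv1\pmod\q$, so that $d\neq0$ and $E[d]\cap E[\q]=0$.
\end{definition}

\begin{theorem}\label{thm-hom}
The map $\Psi_{f,g}:\Gamma(\q)\to\CC$ is a homomorphism.
\end{theorem}

\begin{proof}
Since $d$ acts as the identity on $E[\q]$, equations \eqref{dist} and \eqref{partial} give $\sum_{z\in E[d]}f(z)=d\,f(0)$. Thus adding a constant to $g$ does not change \eqref{psi}, and we may assume that $\langle g\rangle=0$.

Let $e_1,e_2$ be the standard basis of $\OO^2$, and let $\mathcal U$ be the set of unimodular vectors congruent to $e_1$ or to $e_2$ modulo $\q$. For $s,t\in E[\q]\setminus\{0\}$ put $P_{s,t}=(t,-s)^T$. If $u\in\mathcal U$, then $\det(u,P_{s,t})$ equals $-s$ when $u\equiv e_1$ and $-t$ when $u\equiv e_2$. It is never zero, so for $u,u'\in\mathcal U$ we may define
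\[
\{u,u'\}=-\sum_{s,t}\rho_f(s)\rho_g(t)\,S(u,u';P_{s,t}).
\]
Moreover $\sum_{s,t}\rho_f(s)\rho_g(t)R(\det(u,P_{s,t}))=0$ for any function $R$, because the residues of $f$ and those of $g$ each add up to zero. By Lemma \ref{three},
\begin{equation}\label{add}
\{u,u'\}+\{u',u''\}=\{u,u''\}.
\end{equation}
The group $\Gamma(\q)$ preserves $\mathcal U$ and fixes each $P_{s,t}$, so $\{\gamma u,\gamma u'\}=\{u,u'\}$ by \eqref{equiv}. It follows that $\gamma\mapsto\{e_2,\gamma e_2\}$ is a homomorphism.

It remains to compute it. We have $\gamma e_2=(b,d)^T$ and $\det(e_1,\gamma e_2)=d$. Since $ds=s$ and $bs=0$, the solutions of $z_1e_1+z_2\gamma e_2=P_{s,t}$ are
\[
z_1=t-bz,\qquad z_2=z-s,\qquad z\in E[d].
\]
By \eqref{partial}, this gives $\{e_1,\gamma e_2\}=\frac1d\sum_{z\in E[d]}f(z)g(bz)$. In particular $\{e_1,e_2\}=f(0)g(0)$, and \eqref{add} yields $\{e_2,\gamma e_2\}=\Psi_{f,g}(\gamma)$.
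\end{proof}

\begin{definition}(The Dedekind kernel.)
Let $\NN(\q)$ be the set of $\gamma\in\Gamma(\q)$ such that $\Psi_{f,g}(\sigma\gamma\sigma^{-1})=0$ for all $\sigma\in SL_2(\OO)$ and all choices of $L,f,g$ as above.
\end{definition}

By construction $\NN(\q)$ is a normal subgroup of $SL_2(\OO)$. The quotient $\Gamma(\q)/\NN(\q)$ is finitely generated and embeds in a product of copies of $\CC$. It is therefore free abelian.

\section{Congruence covers and residue symbols}\label{sec-app}

In this section we prove Theorem \ref{main}. The arithmetic input is the existence of test functions with prescribed integrality properties. We state it first and postpone its proof.

\subsection{Integral test functions}
Let $\p$ be a prime dividing $\q$, and let $v$ be a valuation of $\overline\Q$ extending $\mathrm{ord}_\p$. We say that $h\in\FF(L,\q)$ is \emph{$v$-integral} if $h(z)$ is algebraic and $v(h(z))\geq0$ for every \emph{nonzero} torsion point $z$ whose annihilator is prime to $\q$. No condition is imposed on $h(0)$.

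\begin{lemma}\label{key}
Let $\q,\p$ and $v$ be as above.
\begin{enumerate}
\item Suppose that $\Nm\q\geq5$. Then there are a lattice $L$ and $v$-integral functions $f,g\in\FF(L,\q)$, with algebraic values at $0$, such that
\[
\langle f\rangle=0\qquad\text{and}\qquad v\big(f(0)g(0)\big)<1-2\,\mathrm{ord}_\p(\q).
\]
\item Suppose that $m\in\{2,3,4\}$, that $K$ contains the group $\mu_m$ of $m$-th roots of unity, and that $\p\mid m$ and $m\mid\q$. Then there are a lattice $L$ and a $v$-integral function $\theta\in\FF(L,\q)$ such that
\begin{equation}\label{unity}
\sum_{\zeta\in\mu_m}\theta(\zeta z)=1 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
This occupies Section \ref{sec-proof}.
\end{proof}

\subsection{The congruence tower}

\begin{theorem}\label{thm-cong}
If $\Nm\q\geq5$, then $\NN(\q)\subset\Gamma(\q^2)$.
\end{theorem}

\begin{proof}
Let $\gamma\in\NN(\q)$ and $\p\mid\q$, and take $f,g$ as in Lemma \ref{key}(1). The equation $\Psi_{f,g}(\gamma)=0$ reads
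\[
(d-1)f(0)g(0)=\sum_{z\in E[d]\setminus\{0\}}f(z)g(bz).
\]
As $b$ is prime to $d$, the points $bz$ on the right are nonzero, so every term is $v$-integral. Hence $\mathrm{ord}_\p(d-1)>2\,\mathrm{ord}_\p(\q)-1$. This holds for all $\p\mid\q$, so $d\equiv1\pmod{\q^2}$.

The conjugates of $\gamma$ by $\smat1101$ and $\smat1011$ also lie in $\NN(\q)$. Their lower right entries are $d-c$ and $d+b$. Therefore $b,c\in\q^2$, and then $a\equiv1\pmod{\q^2}$ because $\det\gamma=1$.
\end{proof}

\begin{definition}(RFRS towers.)
A \emph{RFRS tower} for a group $G$ is a chain $G=G_0\supset G_1\supset\cdots$ of normal subgroups of finite index, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i,\Q)$ for every $i$.
\end{definition}

We use the following theorem of Agol \cite[Theorem 5.1]{Ag}; see also \cite{FK}. The statement there asserts the existence of a finite cover. The proof finds that cover inside the given tower, and this is the form used in \cite{AS}.

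\begin{theorem}[Agol]\label{agol}
Let $M$ be a compact, connected, orientable, irreducible $3$-manifold with empty or toroidal boundary. Let $(G_i)$ be a RFRS tower for $\pi_1(M)$, with corresponding covers $M_i$, and let $\phi\in H^1(M,\Z)$ be nonzero. Then for some $i$ the pullback of $\phi$ to $M_i$ lies in the closure of the cone over a fibered face of the Thurston norm ball. In particular, $M_i$ fibers over the circle.
\end{theorem}

\begin{corollary}\label{cor-fiber}
Let $\q_0,\q_1,\dots$ be ideals with $\Nm\q_0\geq5$ and $\q_i^2\subset\q_{i+1}\subsetneq\q_i$ for all $i$. Then the groups $\Gamma(\q_i)$ form a RFRS tower, and $Y(\q_i)$ fibers over the circle for all sufficiently large $i$.
\end{corollary}

\begin{proof}
The groups $\Gamma(\q_i)$ are normal and of finite index in $\Gamma(\q_0)$. Their intersection is trivial because $\Nm\q_i\to\infty$. The kernel of $\Gamma(\q_i)\to H_1(\Gamma(\q_i),\Q)$ lies in $\NN(\q_i)$. By Theorem \ref{thm-cong} it lies in $\Gamma(\q_i^2)\subset\Gamma(\q_{i+1})$. So we have a RFRS tower.

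An element of finite order of $\Gamma(\q_0)$ lies, by induction, in every member of the tower. Thus $\Gamma(\q_0)$ is torsion-free, and $Y(\q_0)$ is an orientable hyperbolic manifold of finite volume. It is the interior of a compact irreducible manifold with toroidal boundary. Its first Betti number is positive, since $\NN(\q_0)\neq\Gamma(\q_0)$. By Theorem \ref{agol} some $Y(\q_i)$ fibers, and then so do all of its finite covers.
\end{proof}

Parts (2) and (3) of Theorem \ref{main} are the cases $\q_i=\q^{i+1}$ and $\q_i=\fn\p^{i+3}$.

\subsection{An elliptic form of Dedekind's congruence}
Let $m,L$ and $\theta$ be as in Lemma \ref{key}(2), and fix a generator $\zeta$ of $\mu_m$. For $j\in\Z/m\Z$ let $[j]$ be its representative in $\{0,\dots,m-1\}$, and put
\[
\theta_j(z)=\theta(\zeta^{-j}z),\qquad f_j=\theta_j-\frac1m .
\]
By \eqref{unity} we have $\sum_jf_j=0$ and $\langle f_j\rangle=f_j(0)=0$. We define the homomorphism
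\begin{equation}
\Psi_m=\frac1m\sum_{j,k\in\Z/m\Z}[k-j]\,\Psi_{f_j,f_k}.
\end{equation}
Below, a congruence modulo $m$ between algebraic numbers means that their difference has valuation at least $v(m)$.

\begin{proposition}\label{gauss}
Let $\gamma\in\Gamma(\q)$, and write the $m$-th power residue symbol as $\leg bd_m=\zeta^{\nu}$. Then
\begin{equation}\label{gauss-eq}
d\,\Psi_m(\gamma)+\frac{(m-1)(\Nm d-1)}{2m}\equiv\nu\pmod m .
\end{equation}
\end{proposition}

\begin{proof}
Put $F(z,z')=\sum_{j,k}[k-j]\,\theta_j(z)\theta_k(z')$. Then $F(\zeta z,\zeta z')=F(z,z')$, and
\[
F(z,z')=\sum_{j,k}[k-j]\,f_j(z)f_k(z')+\frac{m-1}2 .
\]
Since $d$ is prime to $m$, the group $\mu_m$ acts freely on $X=E[d]\setminus\{0\}$. If $H$ is a set of representatives of the orbits, the left-hand side of \eqref{gauss-eq} is therefore
\[
\frac1m\sum_{z\in X}F(z,bz)=\sum_{z\in H}F(z,bz).
\]
Let $h=\sum_j[j]\,\theta_j$. The $\theta_j$ have $v$-integral values on $X$ and add up to $1$. Hence, for $z,z'\in X$,
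\[
F(z,z')\equiv h(z')-h(z)\quad\text{and}\quad h(\zeta z)\equiv h(z)+1\pmod m .
\]
For $z\in H$ write $bz=\zeta^{\nu(z)}z^*$ with $z^*\in H$. The map $z\mapsto z^*$ permutes $H$, so
\[
\sum_{z\in H}F(z,bz)\equiv\sum_{z\in H}\big(h(z^*)+\nu(z)-h(z)\big)=\sum_{z\in H}\nu(z)\pmod m .
\]

The last sum is congruent to $\nu$ by Gauss's lemma for a composite modulus, whose proof we recall. Let $\fa\neq\OO$ divide $d$, and put $\varphi(\fa)=\#(\OO/\fa)^\times$. The points with annihilator $\fa$ contribute to $\prod\zeta^{\nu(z)}$ the root of unity congruent to $b^{\varphi(\fa)/m}$ modulo $\fa$. This is $\leg b{\mathfrak l}_m$ if $\fa$ is a power of a prime $\mathfrak l$, and it is $1$ otherwise.
\end{proof}

\begin{remark}
For $m=2$ we will take $\theta=y/(2y+a_1x+a_3)$, on a Weierstrass model with good reduction at $v$. With $\phi=(a_1x+a_3)/(2y+a_1x+a_3)$, the proposition becomes
\[
\sum_{z\in E[d]}\phi(z)\phi(bz)\equiv\Nm d+1-2\leg bd_2\pmod 8,
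\]
in exact analogy with \eqref{dedekind}. This case is a congruence of the kind studied in \cite{Sc2,It1,It2}, where the use of congruences for division values already appears. The formulation through \eqref{unity} treats all three values of $m$ at once.
\end{remark}

\subsection{Stabilization and the Kubota symbol}
Let $n\geq3$. For a nonzero ideal $\fa$, let $\EL_n(\fa)$ be the normal closure in $SL_n(\OO)$ of the elementary matrices with off-diagonal entry in $\fa$. Let $r(\fa)$ be the largest divisor $r$ of $\#\OO^\times$ such that
\begin{equation}\label{r}
\mathrm{ord}_\p(\fa)\geq\Big(\mathrm{ord}_p(r)+\frac1{p-1}\Big)\mathrm{ord}_\p(p)\qquad\text{for all primes }\p\mid p\mid r .
\end{equation}
We need the following consequence of \cite[Theorems 3.6 and 4.1]{BMS}.

\begin{theorem}[Bass--Milnor--Serre]\label{bms}
The Kubota symbol $\kappa_\fa(\gamma)=\leg bd_{r(\fa)}$ is a homomorphism on $\Gamma(\fa)$, and its kernel is $\Gamma(\fa)\cap\EL_n(\fa)$. It extends to a character of $\Gamma_n(\fa)$.
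\end{theorem}

In \cite{BMS} the symbol is written as $\leg ba$. The two forms are exchanged by inverting $\gamma$ and conjugating by $\mathrm{diag}(1,-1,-1,1,\dots,1)$.

\begin{theorem}\label{thm-stable}
If $\Nm\q\geq5$ and $n\geq3$, then $\NN(\q)$ is contained in the commutator subgroup of $\Gamma_n(\q)$.
\end{theorem}

\begin{proof}
Call this commutator subgroup $C$. It is normal in $SL_n(\OO)$ and contains the elementary matrices $e_{ik}(xy)=[e_{ij}(x),e_{jk}(y)]$ for $x,y\in\q$ and distinct $i,j,k$. Hence it contains $\EL_n(\q^2)$. For $x,y\in\q$, both $C$ and $\NN(\q)$ contain
\[
\delta(x,y)=\left[\begin{pmatrix}1&x\\0&1\end{pmatrix},\begin{pmatrix}1&0\\y&1\end{pmatrix}\right]=\begin{pmatrix}1+xy+x^2y^2&-x^2y\\xy^2&1-xy\end{pmatrix}.
\]

Let $\gamma\in\NN(\q)$. By Theorem \ref{thm-cong} it lies in $\Gamma(\q^2)$, so the lower right entry of $\gamma\delta(x,y)$ is congruent to $d-xy$ modulo $\q^3$. Choose $x$ generating $\q/\q^2$, and then $y\in\q$ with $xy\equiv d-1\pmod{\q^3}$. Replacing $\gamma$ by $\gamma\delta(x,y)$, we may assume that $d\equiv1\pmod{\q^3}$.

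Suppose that $m\in\{2,3,4\}$, $\mu_m\subset K$ and $m\mid\q$. Then $\Nm d\equiv1\pmod{m^3}$ and $\Psi_m(\gamma)=0$, so Proposition \ref{gauss} gives
\begin{equation}\label{trivial}
\leg bd_m=1 .
\end{equation}
Put $r=r(\q^2)$. By \eqref{r}, if $2\mid r$ then $2\mid\q$, if $3\mid r$ then $3\mid\q$, and if $4\mid r$ then $K=\Q(i)$ and $(1+i)^3\mid\q$. Thus \eqref{trivial} shows that $\kappa_{\q^2}(\gamma)=1$, except possibly when $K=\Q(i)$ and $(1+i)^3$ exactly divides $\q$. Outside this case, $\gamma\in\EL_n(\q^2)\subset C$ by Theorem \ref{bms}.

In the remaining case, \eqref{trivial} with $m=2$ gives $\kappa_{\q^2}(\gamma)=\pm1$. It suffices to find an element $\delta(x,y)$ with symbol $-1$. Write $\q=(q)$ with $q=(1+i)^3q'$ and $q'$ primary, and put $d'=1-q^2$. Then $d'=1+8(\alpha+\beta i)$ with $\alpha,\beta\in\Z$ and $\alpha+\beta$ odd. As $\Nm d'\equiv1\pmod{16}$, all units have trivial quartic symbol modulo $d'$. Quartic reciprocity and its supplement \cite[Chapter 6]{Le} give
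\[
\leg{q'}{d'}_4=\leg{d'}{q'}_4=1,\qquad\leg{1+i}{d'}_4=i^{(8\alpha-8\beta-64\beta^2)/4}=-1 .
\]
Hence $\kappa_{\q^2}(\delta(q,q))=\leg{-q^3}{d'}_4=-1$, as required.
\end{proof}

Theorems \ref{thm-cong} and \ref{thm-stable} together prove Theorem \ref{main}(1). A homomorphism from a free abelian group to a finite cyclic group lifts to $\Z$, so we also obtain the following.

\begin{corollary}
Suppose that $\Nm\q\geq5$ and $n\geq 3$. Let $\chi$ be a character of $\Gamma_n(\q)$ of finite order $\ell$. Then there is a homomorphism $\phi:\Gamma(\q)/\NN(\q)\to\Z$ such that $\chi(\gamma)=e^{2\pi i\phi(\gamma)/\ell}$ for all $\gamma\in\Gamma(\q)$. In particular, the Kubota symbol $\kappa_\q$ has this form, and it is trivial on the torsion subgroup of $H_1(\Gamma(\q),\Z)$.
\end{corollary}

\section{Proof of Lemma \ref{key}}\label{sec-proof}

\subsection{Strategy of the proof}
We work on a smooth model of $E$ at $v$. The size of a function at a point is then controlled by how closely the point approaches the poles. A nonzero torsion point whose annihilator is prime to $\q$ stays away from $E[\q]$, and this gives integrality. The origin, in contrast, meets $E[\q]\setminus\{0\}$ with total multiplicity $\mathrm{ord}_\p(\q)$, and this gives the denominator. To obtain mean value zero we take the difference of a function and one of its translates. This loses part of the denominator, but the loss is less than $1$ when $\Nm\q\geq5$. Part (2) is proved by explicit formulas.

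By the theory of complex multiplication \cite[Chapter II]{Si}, we may choose $L$ so that $E$ is defined over $\overline\Q$, and any such curve has potentially good reduction. Let $R$ be the valuation ring of $v$ in a number field containing $K$ over which $E$ has good reduction at $v$. We enlarge this field whenever necessary, so that the torsion points under discussion are rational. Let $\mathcal E$ be a smooth model
\begin{equation}\label{weier}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6
\end{equation}
over $R$. Each $\alpha\in\OO$ acts on $\mathcal E$. In the formal parameter $T=-x/y$ the action is $[\alpha](T)=\alpha T+\cdots\in R[[T]]$.

\subsection{Reduction of torsion points}
For a nonzero point $z\in E(\overline\Q)$, put $\iota(z)=v(T(z))$ if $z$ reduces to the origin, and $\iota(z)=0$ otherwise. By translation, a local equation of the section $t$ of $\mathcal E$ has valuation $\iota(z-t)$ at a point $z\neq t$.

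\begin{lemma}\label{iota}
Let $z$ be a nonzero torsion point and let $\fa$ be a nonzero ideal.
\begin{enumerate}
\item If $z$ is not killed by a power of $\p$, then $\iota(z)=0$.
\item We have $\sum_{t\in E[\fa]\setminus\{0\}}\iota(t)=\mathrm{ord}_\p(\fa)$.
\item If $z$ has annihilator $\p^e$, then $\iota(z)=1/\varphi(\p^e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For nonzero $\alpha\in\OO$ the map $[\alpha]$ is finite and flat. So the pullback of the zero section is the sum of the sections in $E[\alpha]$. After removing the zero section itself, a local equation of this divisor near the origin is $[\alpha](T)/T$, whose value at the origin is $\alpha$. This proves (2) for principal ideals.

In particular, a nonzero point with annihilator prime to $\p$ does not reduce to the origin. Since the kernel of reduction is an $\OO$-module, (1) follows. For general $\fa$, choose $\alpha$ with $\mathrm{ord}_\p(\alpha)=\mathrm{ord}_\p(\fa)$. Then $E[\alpha]$ and $E[\fa]$ have the same $\p$-primary part, and (2) follows from (1).

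Finally, the $\varphi(\p^e)$ points with annihilator $\p^e$ are permuted transitively by the $[\alpha]$ with $\alpha\notin\p$. These maps preserve $v(T)$ on the formal group, so $\iota$ takes the same value at all of the points. The sum of the values is $1$, by (2) applied to $\p^e$ and $\p^{e-1}$.
\end{proof}

\begin{lemma}\label{sections}
Let $\Delta=\sum_tn_t(t)$ be a divisor of degree at least $2$ supported on torsion points, and let $s$ be a torsion point outside its support. There is a function $h$ on $E$, defined over $\overline\Q$, with $\mathrm{div}(h)\geq-\Delta$, such that
\[
v(h(z))\geq-\sum_tn_t\,\iota(z-t)
\]
for all $z\in E(\overline\Q)$ outside the support of $\Delta$, with equality for $z=s$.
\end{lemma}

\begin{proof}
Extend $\Delta$ to $\mathcal E$ as a combination of sections. The associated line bundle has degree at least $2$ on each fiber. On the special fiber it therefore has no base point and no $H^1$, so every section there lifts to $\mathcal E$. Choose a global section $h$ which generates the bundle at the reduction of $s$. Near the reduction of $z$ we have $h=h_1/h_2$, where $h_2$ is a local equation of $\Delta$ and $h_1$ is regular. For $z=s$ the function $h_1$ is a unit. Since $v(h_2(z))=\sum_tn_t\,\iota(z-t)$, the lemma follows.
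\end{proof}

\subsection{Proof of part (1)}
Put $e=\mathrm{ord}_\p(\q)$, and let $\Sigma$ be the sum of the points of $E[\q]$, a divisor of degree $\Nm\q\geq5$. Let $z$ be a nonzero torsion point with annihilator prime to $\q$. By Lemma \ref{iota}(1),
\begin{equation}\label{away}
\iota(z-t)=0\qquad\text{for all }t\in E[\q].
\end{equation}

Apply Lemma \ref{sections} with $\Delta=\Sigma-(0)$ and $s=0$, and call the resulting function $g$. It lies in $\FF(L,\q)$ and is $v$-integral by \eqref{away}. By Lemma \ref{iota}(2) we have $v(g(0))=-e$.

Next let $s$ be a generator of the $\OO$-module $E[\q]$. Apply Lemma \ref{sections} to this point and to $\Delta=\Sigma-2(0)-(s)$, which has degree at least $2$. We obtain a function $h$ which vanishes at $0$, whose poles are simple and lie in $E[\q]\setminus\{0,s\}$, and which satisfies
\[
v(h(s))=-\sum_{t\in E[\q]\setminus\{s\}}\iota(s-t)+2\iota(s)=-e+2\iota(s).
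\]
Define
\begin{equation}
f(z)=h(z+s)-h(z).
\end{equation}
This function is regular at $0$, so it lies in $\FF(L,\q)$. It has mean value zero, it is $v$-integral by \eqref{away}, and $f(0)=h(s)$. Therefore
\[
v\big(f(0)g(0)\big)=-2e+2\iota(s).
\]
If $\q$ is not a power of $\p$, then $\iota(s)=0$. If $\q=\p^e$, then $\iota(s)=1/\varphi(\q)\leq2/\Nm\q<1/2$. In both cases the valuation is less than $1-2e$.\qed

\subsection{Proof of part (2)}
Throughout, $z$ is a nonzero torsion point with annihilator prime to $m$. By Lemma \ref{iota}(1), neither $z$ nor $mz$ reduces to the origin. In particular the coordinates of $z$ on any smooth Weierstrass model are $v$-integral. In each case we construct $\theta\in\FF(L,m\OO)\subset\FF(L,\q)$.

\subsubsection{The case $m=2$}
On the model \eqref{weier} put
\[
\theta^{(2)}=\frac y{2y+a_1x+a_3}.
\]
This function is regular at the origin, and has at most simple poles at the points of order $2$. Negation sends $y$ to $-y-a_1x-a_3$ and changes the sign of the denominator, which gives \eqref{unity}. The denominator is a unit at $z$, because $2z$ does not reduce to the origin. So $\theta^{(2)}$ is $v$-integral.

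\subsubsection{The case $m=3$}
Here $K=\Q(\sqrt{-3})$, and we take the curve $y^2=x^3-1$. A generator $\zeta$ of $\mu_3$ multiplies $x$ by a primitive cube root of unity. The nonzero points of $E[3]$ are the zeros of $x(x^3-4)$, and these zeros are simple. Hence
\[
\theta^{(3)}=\frac13\left(1+\frac2x+\frac{3x(1-x)}{4-x^3}\right)
\]
lies in $\FF(L,3\OO)$ and satisfies \eqref{unity}.

Let $\lambda=1-\zeta$, so that $v(\lambda^2)=v(3)$. The substitution $x=1+\lambda X$, $y=\lambda^{3/2}Y$ gives the model $Y^2=X(X+1)(X+1+\zeta)$, which is smooth at $v$. Thus at $z$ the numbers $x-1$, $x-\zeta$ and $x-\zeta^2$ are all divisible by $\lambda$. It follows that $x$ is a unit, that $3$ divides $1+x+x^2$, and that $\lambda$ divides $w=(x^3-1)/3$. Now
\[
3\theta^{(3)}=\frac{(1+x+x^2)-3w}x+\frac{x(1-x)w}{1-w},
\]
and both terms are divisible by $3$ at $z$. So $\theta^{(3)}$ is $v$-integral.

\subsubsection{The case $m=4$}
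Here $K=\Q(i)$, and we take the curve $y^2=x^3+x$, on which $i$ sends $x$ to $-x$. Its division polynomials satisfy
\[
\psi_3=3x^4+6x^2-1,\qquad\psi_4/\psi_2=2G(x),\qquad G(x)=x^6+5x^4-5x^2-1 .
\]
Fix a root $\xi$ of $\psi_3$, and note that $v(\xi)=0$.

The discriminant of the curve is $-64$. A smooth model therefore has a coordinate $X$ with $x=\beta^2X+x_0$, where $v(\beta^2)=v(2)$. Since $X$ is integral both at $z$ and at the points of order $3$, we have
\begin{equation}\label{xi}
x(z)\equiv\xi\pmod2,\qquad x(z)^2\equiv\xi^2\pmod4 .
\end{equation}
On the smooth model the function $\psi_4/\psi_2$ equals $2\beta^{-12}G(x)$. It is a unit at $z$, because $4z$ does not reduce to the origin. Hence $v(G(x(z)))=5\,v(2)$. Put
\[
\eta=\frac12\left(1+\frac x\xi\Big(1-\frac{(x^2-\xi^2)^3}{G(x)}\Big)\right).
\]
By \eqref{xi}, the quotient $(x^2-\xi^2)^3/G(x)$ is divisible by $2$ at $z$, and $x/\xi\equiv1\pmod 2$ there. So $\eta$ is $v$-integral.

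The function $\eta$ is even and satisfies $\eta(z')+\eta(iz')=1$ identically. It is regular at the origin, and has at most simple poles at the points of $E[4]\setminus E[2]$. Let $\theta^{(2)}$ be the function of the first case, formed on a smooth model of the present curve. The poles of $\eta$ and $\theta^{(2)}$ are disjoint, so $\theta^{(4)}=\eta\,\theta^{(2)}$ is a $v$-integral element of $\FF(L,4\OO)$. Finally,
\[
\sum_{\zeta\in\mu_4}\theta^{(4)}(\zeta z')=\eta(z')+\eta(iz')=1 .
\]
This completes the proof of Lemma \ref{key}.\qed

\end{document}
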